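\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newenvironment{remark}{\smallskip\noindent{\em Remark:}}{\smallskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}
\title{\Large Private All-Pairs Minimum Cut Values with Polylogarithmic Error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how accurately the minimum cut values between all pairs of vertices of a weighted graph can be published under differential privacy. For undirected graphs on $n$ vertices, the best known bounds on the additive error were $\tilde O(\sqrt n)$ and $\Omega(\log^{3/2} n)$~\cite{values}. We show that the optimal error is polylogarithmic, and that this depends on the graph being undirected:
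\begin{enumerate}
\item for undirected graphs, there is a pure $\eps$-differentially private mechanism with error $O(\log^{10} n/\eps)$;
\item for directed graphs, a simple linear reconstruction attack forces error $\Omega(n)$.
\end{enumerate}
The first result has two ingredients. The main one linearizes the optimization problem that defines the release, in loose analogy with the attacks of Kasiviswanathan, Rudelson and Smith~\cite{KRS}. It shows that after an arbitrary change of total weight $B$ to a known graph, all the new cut values can be described to within $\alpha$ by $O((B/\alpha)\log^2 n)$ bits. The other ingredient converts this limit on what an attacker can reconstruct into a private mechanism. The mechanism is not computationally efficient.
\end{abstract}

\section{Introduction}
The aim of private graph analysis is to publish structural information about a network without exposing its individual links. One of the most basic pieces of such information is how well two vertices $x,y$ are connected. This is measured by the value $\lambda(x,y)$ of a minimum cut separating them, which is also the value of a maximum flow between them.

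We work with differential privacy, introduced by Dwork, McSherry, Nissim and Smith~\cite{DMNS}. The vertex set $V$, with $|V|=n$, is public. The data is a vector $w$ of nonnegative weights on the pairs of vertices. A missing edge has weight zero, so the edge set is private as well.

\begin{definition}[Privacy and Accuracy]
A mechanism $\mathcal M$ is $(\eps,\delta)$-private if, for all $w,w'$ with $\|w-w'\|_1\le 1$ and all events $E$,
\[ \Pr[\mathcal M(w)\in E]\le e^{\eps}\Pr[\mathcal M(w')\in E]+\delta. \]
It is $\eps$-private (or pure) if this holds with $\delta=0$. It releases a vector-valued statistic $F$ with error $\alpha$ and failure probability $\beta$ if $\Pr[\|\mathcal M(w)-F(w)\|_\infty>\alpha]\le\beta$ for every $w$.
\end{definition}

\paragraph{Minimum Cut Queries.}
In this discussion the privacy parameters are constants, and $\tilde O$, $\tilde\Theta$ hide polylogarithmic factors. If the cuts themselves must be published, the optimal error is $\tilde\Theta(n)$, by work of Dalirrooyfard, Mitrovi\'c and Nevmyvaka~\cite{DMN} and Aamand \emph{et al.}~\cite{trees}. The lower bound does not apply to the values alone. A single value can be released with constant error, and independent Gaussian noise on all $\binom n2$ values gives error $\tilde O(n)$.

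Recently, Aamand, Chen, Dalirrooyfard, Mitrovi\'c, Silwal and Xu~\cite{values} reduced the error for all pairs to $\tilde O(\sqrt n)$ under approximate privacy. They also proved a lower bound of $\Omega(\log^{3/2}n)$. This left open whether the error must be polynomial in $n$. For the analogous problem of all-pairs distances it must be, and the best exponent is known to lie between $1/4$ and $1/3$ (see~\cite{dist1,dist2}).

\paragraph{Linear Reconstruction Attacks.}
Polynomial lower bounds often come from attacks that recover the data from the release, beginning with those of Dinur and Nissim~\cite{DN}. Kasiviswanathan, Rudelson and Smith~\cite{KRS} showed that linear attacks also apply to statistics defined by nonlinear optimization. Their observation is that the optimality condition of such a problem is a sum over records, and hence a linear constraint on the secret bits. The strength of the attack is then governed by the geometry of the constraint matrix.

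Minimum cuts have a linearization of the same kind. As the weights move along a segment, the derivative of the optimal value is the linear query defined by the optimal cut. In directed graphs this leads to a successful attack. In undirected graphs we use it in the opposite direction, to bound the information available to \emph{any} attack.

\paragraph{Our Results.} We determine the optimal error up to polylogarithmic factors.
\begin{enumerate}
\item All minimum cut values of an undirected graph can be released $\eps$-privately with error $O(\log^{10}n/\eps)$ and failure probability $1/n$ (Theorem~\ref{thm:main}). The weights need not be bounded. Together with the lower bound of~\cite{values}, this shows that the optimal error is $\log^{\Theta(1)}n$.
\item For directed graphs the optimal error under approximate privacy is $\tilde\Theta(n)$ (Theorem~\ref{thm:dir}). This is a short application of known attacks, included for contrast.
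\end{enumerate}
The first result is information-theoretic. We do not know a polynomial-time mechanism with polylogarithmic error, and we have not tried to optimize the exponent $10$.

\paragraph{Techniques for Bounding Reconstruction.}
Suppose an attacker knows a graph $f$, and the true graph $g$ satisfies $\|g-f\|_1\le B$. After linearization, the change in a cut value is an average of linear measurements of $g-f$. Optimal cuts for non-crossing constraints do not cross, so these measurements have total variation $O(B)$ along a tree. This suggests that $O(B/\alpha)$ numbers should determine the rest up to $\alpha$.

The difficulty is that the tree depends on the secret $g$, and describing it can take $\Omega(n)$ bits. We therefore describe only the positions of a few sampled vertices, and let minimum cuts of $f$ place all the others. Many vertices may be placed wrongly. An uncrossing inequality for many sets shows that, for most pairs, the wrong placements do not affect the answer. The argument also uses the disjointness of isolating cuts~\cite{LP,AKT}, leave-one-out sampling~\cite{GW}, and the minimax argument that Moran and Yehudayoff~\cite{MY} used for sample compression.

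\paragraph{Techniques for Deriving the Mechanism.}
A bound of this form rules out packing lower bounds~\cite{HT}. It does not immediately give a mechanism, because the description refers to $f$, and no such nearby graph is public. Instead, we publish a sequence of labels of doubling length. Each is chosen by the exponential mechanism~\cite{MT} with an inverse sensitivity score~\cite{AD}, and each prevents later choices from drifting away from the truth. The labels come from Le Cam's method of testing against a net~\cite{LeCam}. They yield an estimate of the gradient of a smoothed maximum error. We then run steepest descent in the $\ell_\infty$ norm, as in Sherman's maximum flow algorithm~\cite{Sherman}.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects notation and standard facts. Section~\ref{sec:undir} treats undirected graphs. We first reduce the release problem to a bound on reconstruction (Section~\ref{sec:reduce}), and then prove that bound (Section~\ref{sec:cover}). Section~\ref{sec:dir} treats directed graphs. The appendices contain the proofs of two uncrossing lemmas.

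\section{Preliminaries}\label{sec:prelim}
\paragraph{Notation.}
Let $\W$ be the set of nonnegative weight vectors on the pairs of $V$, where $n\ge2$. For any real vector $z$ on the pairs and any $X\subseteq V$, put $z(X)=\sum_{x\in X,\,y\notin X}z_{xy}$. We write $Y+x$ for $Y\cup\{x\}$, write $Y-x$ for $Y\setminus\{x\}$, and identify a vertex with its singleton. For $\mathcal C\subseteq\W$, let $\dist(w,\mathcal C)=\inf_{w'\in\mathcal C}\|w-w'\|_1$. Total variation distance is denoted by $\TV$, and logarithms are natural.

\subsection{Background on Minimum Cuts.}
For $w\in\W$ and $Y,N\subseteq V$, define
\[ \kappa_w(Y,N)=\min\{w(X): Y\subseteq X\subseteq V\setminus N\}, \]
with value $+\infty$ if $Y\cap N\ne\emptyset$. Thus $\lambda_w(x,y)=\kappa_w(x,y)$, and $|\lambda_w(x,y)-\lambda_{w'}(x,y)|\le\|w-w'\|_1$. Cut functions satisfy
\begin{equation}\label{eq:sub}
w(X\cap X')+w(X\cup X')\le w(X)+w(X'),\qquad
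w(X\setminus X')+w(X'\setminus X)\le w(X)+w(X').
\end{equation}
The following standard consequence is proved in Appendix~\ref{app:uncross}.

\begin{lemma}\label{lem:uncross}
For disjoint $Y,N$, the problem defining $\kappa_w(Y,N)$ has a unique inclusion-minimal solution $X_w(Y,N)$. If $Y',N'$ are also disjoint, then:
\begin{enumerate}
\item if $Y\subseteq Y'$ and $N\supseteq N'$, then $X_w(Y,N)\subseteq X_w(Y',N')$;
\item if $Y\subseteq N'$ and $Y'\subseteq N$, then $X_w(Y,N)\cap X_w(Y',N')=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{theorem}[Gomory and Hu~\cite{GH}]\label{thm:GH}
For every $w\in\W$ there is a tree $\T$ on $V$ with the following property. Give each tree edge the value $w(S)$, where $S$ is either component left by deleting that edge. Then $\lambda_w(x,y)$ is the least value on the tree path between $x$ and $y$.
\end{theorem}

\subsection{Background on Differential Privacy.}
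An adaptive composition of $\eps_i$-private mechanisms is $(\sum_i\eps_i)$-private. If $\|F(w)-F(w')\|_1\le M\|w-w'\|_1$, then adding independent Laplace noise of scale $M/\eps$ to each coordinate of $F$ is $\eps$-private~\cite{DMNS}. We use the exponential mechanism in the following form.

\begin{theorem}[McSherry and Talwar~\cite{MT}]\label{thm:exp}
Let $\mathcal C_1,\dots,\mathcal C_t$ be fixed nonempty subsets of $\W$. On input $w$, choose $j$ with probability proportional to $\exp(-\eps\,\dist(w,\mathcal C_j)/2)$. This is $\eps$-private, and for every $u>0$, with probability at least $1-e^{-u}$,
\[ \dist(w,\mathcal C_j)\le\min_i\dist(w,\mathcal C_i)+\frac{2(\log t+u)}{\eps}. \]
\end{theorem}

\section{Releasing Minimum Cut Values of Undirected Graphs}\label{sec:undir}
\paragraph{Problem Statement.}
Given $w\in\W$, we wish to release the vector $\lambda_w$ of all $\binom n2$ values $\lambda_w(x,y)$, with small error in every coordinate.

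\paragraph{Our Results.} The following is our main theorem.

\begin{theorem}\label{thm:main}
For all $\eps>0$ and $\beta\in(0,1)$, there is an $\eps$-private mechanism that releases $\lambda_w$ with failure probability $\beta$ and error
\[ O\!\left(\frac{\log^2 n\cdot\log^8(n/\beta)}{\eps}\right). \]
\end{theorem}

\begin{remark}
The output can be taken to be a weighted tree on $V$, with the same error. Take a maximum spanning tree of the released values, and answer each pair by the least value on its tree path. This answer is at least the value released for the pair. It exceeds $\lambda_w(x,y)$ by at most the error, since $\lambda_w(x,y)\ge\min\{\lambda_w(x,v),\lambda_w(v,y)\}$ for every other vertex $v$.
\end{remark}

\subsection{Reducing to a Bound on Reconstruction.}\label{sec:reduce}
The next definition says that an attacker who knows the data up to distance $B$ can simulate an $\alpha$-accurate release from $O(LB/\alpha)$ bits of advice.

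\begin{definition}[Compressible Statistic]
Let $L\ge1$. A map $F:\W\to\R^M$ is $L$-compressible if $\|F(w)-F(w')\|_\infty\le\|w-w'\|_1$ for all $w,w'$, and if, for all $f\in\W$ and $B,\alpha>0$, the set
\[ \{F(g): g\in\W,\ \|g-f\|_1\le B\} \]
can be covered by at most $\exp(LB/\alpha)$ balls of $\ell_\infty$ radius $\alpha$.
\end{definition}

\begin{theorem}\label{thm:reduce}
Let $F:\W\to\R^M$ be $L$-compressible, and let $\Lambda=\lceil\log(20M/\beta)\rceil$. Then $F$ can be released $\eps$-privately with error $O(L\Lambda^8/\eps)$ and failure probability $\beta$.
\end{theorem}

Theorem~\ref{thm:cover} below shows that $w\mapsto\lambda_w$ is $O(\log^2n)$-compressible. Theorem~\ref{thm:main} then follows from Theorem~\ref{thm:reduce} with $M=\binom n2$.

\paragraph{Estimating the Gradient of the Error.}
Fix a public estimate $y\in\R^M$ and a scale $\sigma>0$. Let $\Omega=\{1,\dots,M\}\times\{-1,1\}$. For $v\in\R^M$, define a distribution on $\Omega$ by
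\[ \pi_v(q,s)\propto\exp\big(s(v_q-y_q)/\sigma\big), \]
and abbreviate $\pi_{F(w)}$ to $\pi_w$. Comparing numerators and normalizing constants gives
\begin{equation}\label{eq:soft}
\|v-v'\|_\infty\le\xi\sigma\quad\Longrightarrow\quad \pi_v\le e^{2\xi}\pi_{v'}\ \text{ pointwise, and }\ \TV(\pi_v,\pi_{v'})\le2\xi.
\end{equation}

\begin{lemma}\label{lem:label}
Let $r>0$ and $\eta\in(0,1)$, and let $t>32Lr/(\eta^4\sigma)$ be an integer. There is a labeling $c:\W\to\Omega^t$ such that $c(w)=c(w')$ and $\|w-w'\|_1\le r$ together imply $\TV(\pi_w,\pi_{w'})\le\eta$.
\end{lemma}
\begin{proof}
Call $w,w'$ \emph{rivals} if $\|w-w'\|_1\le r$ and $\TV(\pi_w,\pi_{w'})>\eta$. Let $c(w)$ be the first sequence $a\in\Omega^t$ such that $\pi_w^{\otimes t}(a)>\pi_{w'}^{\otimes t}(a)$ for every rival $w'$ of $w$. Two rivals cannot receive the same label, so we only need to show that such a sequence exists.

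Put $\xi=\eta^2/8$. Cover the image under $F$ of the $r$-ball around $w$ by at most $\exp(8Lr/(\eta^2\sigma))$ balls of radius $\xi\sigma$. Consider a center $v$ whose ball contains $F(w')$ for some rival $w'$. By~\eqref{eq:soft} and the standard inequality $\sum\sqrt{\pi\pi'}\le\sqrt{1-\TV(\pi,\pi')^2}$,
\[ \sum_\Omega\sqrt{\pi_v\pi_w}\le e^{\xi}\sum_\Omega\sqrt{\pi_{w'}\pi_w}\le e^{\xi-\eta^2/2}. \]
Draw $a\sim\pi_w^{\otimes t}$. If any rival covered by $v$ gives $a$ probability at least $\pi_w^{\otimes t}(a)$, then $e^{2\xi t}\pi_v^{\otimes t}(a)/\pi_w^{\otimes t}(a)\ge1$. By Markov's inequality applied to the square root of this ratio, that event has probability at most $e^{2\xi t-\eta^2t/2}=e^{-\eta^2t/4}$. By the choice of $t$, the sum over all centers is less than $1$.
\end{proof}

\begin{lemma}\label{lem:grad}
There is an absolute constant $C_1\ge1$ and a $(C_1L\Lambda^6/\sigma)$-private mechanism whose output is a distribution $\hat\pi$ on $\Omega$ satisfying $\TV(\hat\pi,\pi_w)\le1/10$ with probability at least $1-3\Lambda e^{-4\Lambda}$.
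\end{lemma}
\begin{proof}
Note that $\Lambda\ge3$. Set
\[ J=3\Lambda,\quad \eta=\frac1{10(J+1)},\quad \eps_0=\frac{1200L\Lambda}{\eta^4\sigma},\quad t_j=2^j,\quad B_j=\frac{12t_j\Lambda}{\eps_0}. \]
For $1\le j<J$, let $c_j$ be the labeling from Lemma~\ref{lem:label} with $r=3B_j$ and $t=t_j$. Its hypothesis holds because $32Lr/(\eta^4\sigma)=0.96\,t_j$. Since $t_J=8^\Lambda\ge2M/\eta$, we can choose $c_J(w)\in\Omega^{t_J}$ so that its empirical distribution is within $\eta$ of $\pi_w$ in total variation. All these labelings are fixed functions on $\W$, independent of the actual input.

Start with $\W_0=\W$. At step $j=1,\dots,J$, partition $\W_{j-1}$ into its nonempty classes according to $c_j$. Choose one class $\W_j$ using Theorem~\ref{thm:exp} with parameter $\eps_0$. Output the empirical distribution $\hat\pi$ of the label $c_J$ common to $\W_J$. The privacy cost is $J\eps_0=O(L\Lambda^6/\sigma)$.

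At step $j$ there are at most $(2M)^{t_j}$ classes, and the nearest is at distance $\dist(w,\W_{j-1})$ from $w$. Except with probability $e^{-4\Lambda}$, therefore,
\[ \dist(w,\W_j)\le\dist(w,\W_{j-1})+\frac{2(t_j\Lambda+4\Lambda)}{\eps_0}\le\dist(w,\W_{j-1})+\frac{6t_j\Lambda}{\eps_0}. \]
If this holds at all steps, then $\dist(w,\W_j)<B_j$ for every $j$. Pick $w_j\in\W_j$ with $\|w_j-w\|_1\le B_j$.

For $j<J$, the points $w_j$ and $w_{j+1}$ have the same label $c_j$ and are at distance at most $3B_j$. Thus $\TV(\pi_{w_j},\pi_{w_{j+1}})\le\eta$. Also, $\TV(\pi_w,\pi_{w_1})\le2B_1/\sigma\le\eta$ by~\eqref{eq:soft}, and $\TV(\pi_{w_J},\hat\pi)\le\eta$. These errors sum to at most $(J+1)\eta=1/10$.
\end{proof}

\paragraph{Setting up the Mechanism.}
The distribution $\pi_w$ determines the gradient of the potential
\[ \Psi_\sigma(y)=\sigma\log\sum_{(q,s)\in\Omega}\exp\big(s(F_q(w)-y_q)/\sigma\big). \]
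Writing $D(y)=\|F(w)-y\|_\infty$, we have $D(y)\le\Psi_\sigma(y)\le D(y)+\sigma\Lambda$. A \emph{step at scale $\sigma$} obtains $\hat\pi$ from Lemma~\ref{lem:grad} and replaces $y$ by $y'=y+\sigma u/4$, where $u_q\in\{-1,1\}$ is a sign of $\hat\pi(q,1)-\hat\pi(q,-1)$.

\begin{proof}[Proof of Theorem~\ref{thm:reduce}]
We first show that if $\TV(\hat\pi,\pi_w)\le1/10$, then
\begin{equation}\label{eq:descent}
\Psi_\sigma(y')\le\max\{\Psi_\sigma(y)-\sigma/16,\ 3\sigma\Lambda\}.
\end{equation}
If $D(y)<\sigma\Lambda$, then $\Psi_\sigma(y')\le2\sigma\Lambda+\sigma/4\le 3\sigma\Lambda$. Otherwise, the sum defining $\Psi_\sigma(y)$ is at least $20M$, while for each $q$ the smaller of its two terms is at most $1$. Hence the vector $G_q=\pi_w(q,1)-\pi_w(q,-1)$ has $\|G\|_1\ge0.9$. The corresponding vector $\hat G$ for $\hat\pi$ satisfies $\|\hat G-G\|_1\le0.2$. It follows that $\langle u,G\rangle\ge\|\hat G\|_1-0.2\ge1/2$, and
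\[ \exp\frac{\Psi_\sigma(y')-\Psi_\sigma(y)}{\sigma}=\E_{(q,s)\sim\pi_w}\,e^{-su_q/4}\le1-\frac{\langle u,G\rangle}4+\frac1{16}\le1-\frac1{16}. \]
This proves~\eqref{eq:descent}.

Let $\sigma_*=256C_1L\Lambda^7/\eps$ and $h=\lceil\log_2M\rceil$. The mechanism initializes $y$ by adding Laplace noise of scale $2M/\eps$ to $F(w)$ and rounding to multiples of $1/\eps$. For each $\sigma=2^h\sigma_*,2^{h-1}\sigma_*,\dots,\sigma_*$, it then performs $64\Lambda$ steps at scale $\sigma$. It outputs the final $y$. The privacy cost is at most
\[ \frac\eps2+2\cdot64\Lambda\cdot\frac{C_1L\Lambda^6}{\sigma_*}=\eps. \]

Except with probability $Me^{-\Lambda}$, initially $D(y)\le3M\Lambda/\eps\le6\cdot2^h\sigma_*\Lambda$. Suppose that the steps at scale $\sigma$ begin with $D(y)\le6\sigma\Lambda$, so that $\Psi_\sigma(y)\le7\sigma\Lambda$. By~\eqref{eq:descent}, they end with $D(y)\le3\sigma\Lambda$. This is the required starting condition at scale $\sigma/2$. The final error is thus at most $3\sigma_*\Lambda$. There are at most $3\Lambda$ scales, so the total failure probability is at most $Me^{-\Lambda}+576\Lambda^3e^{-4\Lambda}\le3Me^{-\Lambda}\le\beta$.
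\end{proof}

\subsection{Covering Properties of Minimum Cut Values.}\label{sec:cover}
We now prove the bound on reconstruction.

\begin{theorem}\label{thm:cover}
The map $w\mapsto\lambda_w$ is $O(\log^2n)$-compressible.
\end{theorem}

It is enough to describe most values correctly, under any given distribution on pairs.

\begin{proposition}\label{prop:weak}
Fix $f\in\W$, $\alpha>0$ and an integer $b\ge1$. There is a family $\mathcal F$ of $n^{O(b)}$ functions from pairs to $\R\cup\{+\infty\}$ with the following property. For every $g\in\W$ with $\|g-f\|_1\le b\alpha$, and every distribution $\mu$ on pairs, some $h\in\mathcal F$ satisfies
\[ \Pr_{\{x,y\}\sim\mu}\big[|h(x,y)-\lambda_g(x,y)|>4\alpha\big]\le1/4. \]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Fix $g$ as in the proposition. By the minimax theorem, there is a distribution on $\mathcal F$ under which each pair has error above $4\alpha$ with probability at most $1/4$. Take an odd number $O(\log n)$ of independent draws. By Hoeffding's inequality and a union bound, with positive probability their coordinatewise median is within $4\alpha$ of $\lambda_g$ on every pair. There are only $\exp(O(b\log^2n))$ possible medians.

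To cover the image of a $B$-ball at radius $\alpha'<B$, use $\alpha=\alpha'/4$ and $b=\lceil4B/\alpha'\rceil\le5B/\alpha'$. If $\alpha'\ge B$, the single center $\lambda_f$ suffices.
\end{proof}

For the rest of this section, fix $f,g,\alpha,b,\mu$ as in Proposition~\ref{prop:weak}. Set $k=1000b$ and $K=4000k$.

\subsubsection{Linearizing the Optimization.}
Let $z=g-f$. Define the \emph{mass} of $X\subseteq V$ by $m(X)=\sum_{x\in X}\sum_{y\ne x}|z_{xy}|$. Then
\begin{equation}\label{eq:mass}
m(V)\le2b\alpha,\qquad |z(X)|\le m(X),\qquad |z(X)-z(X')|\le m(X\triangle X').
\end{equation}
For $\theta\in[0,1]$, write $X_\theta(Y,N)$ for $X_{f+\theta z}(Y,N)$. If $Y,N$ are disjoint, then $\kappa_{f+\theta z}(Y,N)$ is the minimum of finitely many affine functions of $\theta$. At all but finitely many points, its derivative is the slope of any optimal one. Hence
\begin{equation}\label{eq:lin}
\kappa_g(Y,N)-\kappa_f(Y,N)=\int_0^1z\big(X_\theta(Y,N)\big)\,d\theta.
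\end{equation}
This identity expresses a difference of optimal values as an average of linear measurements of $z$. We first apply it to cuts that avoid a sample of vertices.

\begin{claim}\label{cl:iso}
There is a set $Z_0$ of at most $2k$ vertices such that, with probability at least $1-2b/k$, a pair drawn from $\mu$ has the following property: for each ordering $(x,y)$ of the pair with $x\notin Z_0$,
\begin{equation}\label{eq:iso}
|\kappa_f(x,Z_0+y)-\kappa_g(x,Z_0+y)|\le\alpha.
\end{equation}
\end{claim}
\begin{proof}
Draw $k+1$ independent pairs, and let $U$ be the set of their endpoints. For each $\theta$, the sets $X_\theta(x,U-x)$ with $x\in U$ are disjoint, by Lemma~\ref{lem:uncross}. By~\eqref{eq:mass} and~\eqref{eq:lin},
\[ \sum_{x\in U}|\kappa_f(x,U-x)-\kappa_g(x,U-x)|\le2b\alpha. \]
So at most $2b$ terms exceed $\alpha$. Leave out one pair, and let $Z_0$ consist of the endpoints of the others. If $(x,y)$ orders the omitted pair and $x\notin Z_0$, then $x$ belongs to no other pair and $Z_0+y=U-x$. Thus~\eqref{eq:iso} fails for at most $2b$ choices of the omitted pair. By exchangeability, the expected failure probability is at most $2b/(k+1)$, and some $Z_0$ attains this bound.
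\end{proof}

\subsubsection{Constructing the Decoder.}
\paragraph{Anchors and Segments.}
Let $\T$ be a tree for $g$ as in Theorem~\ref{thm:GH}, rooted arbitrarily. Give each vertex a weight equal to the probability that it belongs to a pair drawn from $\mu$. These weights sum to $2$, and we write $\nu$ for the resulting measure.

Repeatedly mark a deepest vertex whose remaining subtree has weight more than $1/k$, and discard that subtree. This marks at most $2k$ vertices. Every component of $\T$ minus the marked vertices has weight at most $1/k$. Add $Z_0$ and the root to the marked set, and close it under lowest common ancestors. Call the result $A$, the set of \emph{anchors}. Then $|A|\le8k+1\le9k$.

From now on, $p$ ranges over the anchors other than the root. Let $\bar p$ be the nearest proper ancestor of $p$ in $A$. The tree path from $p$ to $\bar p$ is \emph{segment $p$}. Define:
\begin{itemize}
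\item $P_p$, the set of vertices below the bottom edge of the segment (that is, the subtree of $p$);
\item $Q_p$, the set of vertices below its top edge, and $I_p=Q_p\setminus P_p$, its \emph{interior};
\item $e_p$, an edge of least value on the segment, and $S_p$, the set of vertices below $e_p$.
\end{itemize}
Thus $P_p\subseteq S_p\subseteq Q_p$. Put $\tau_p=g(S_p)=\lambda_g(p,\bar p)$. Closure under lowest common ancestors has three consequences.
\begin{itemize}
\item[(S1)] Each $I_p$ is empty or connected in $\T$, and contains no anchor. Hence $\nu(I_p)\le1/k$.
\item[(S2)] For $p\ne p'$, either $Q_p\cap Q_{p'}=\emptyset$, or $Q_p\subseteq P_{p'}$, or $Q_{p'}\subseteq P_p$. In particular, the interiors are disjoint.
\item[(S3)] Every tree edge either has no anchor below it or lies on exactly one segment.
\end{itemize}

\paragraph{The Estimates.}
Given $Z\supseteq A$, put $Y_p=Z\cap P_p$ and $N_p=Z\setminus Q_p$. Since $p\in Y_p$, $\bar p\in N_p$, and $S_p$ is feasible, we have
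\begin{equation}\label{eq:tau}
\kappa_g(Y_p,N_p)=\tau_p.
\end{equation}
We estimate $\kappa_g(Y_p+x,N_p+y)$ by
\[ \ell_p^Z(x,y)=\tau_p+\kappa_f(Y_p+x,N_p+y)-\kappa_f(Y_p,N_p). \]
The decoder's answer $h^Z$ on a pair is the minimum, over both orderings $(x,y)$ of the pair, of $\kappa_f(x,Z_0+y)$ and all the numbers $\ell_p^Z(x,y)$.

\subsubsection{Analysis of the Decoder.}
Draw $K$ independent pairs from $\mu$. From now on, $Z$ consists of $A$ and all their endpoints. Let $Z^i$ consist of $A$ and the endpoints of all pairs except the $i$th. Write $Y_p,N_p$ for the sets defined by $Z$, and $Y_p^i,N_p^i$ for those defined by $Z^i$. We will show that $h^{Z^i}$ is accurate on pair $i$ for most $i$.

Call $(x,y)$ \emph{aligned} with segment $p$ if $x\ne y$, $x\in Q_p$ and $y\notin P_p$. Aligned estimates are controlled by the linearization.

\begin{claim}\label{cl:aligned}
There is a set of at most $2b$ \emph{exceptional} segments, depending on $Z$, with the following property. Let $x,y\in Z$, with $(x,y)$ aligned with $p$. Unless $p$ is exceptional and $I_p$ contains $x$ or $y$,
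\[ |\ell_p^Z(x,y)-\kappa_g(Y_p+x,N_p+y)|\le\alpha. \]
\end{claim}
\begin{proof}
If neither $x$ nor $y$ lies in $I_p$, then $x\in Y_p$ and $y\in N_p$. Both quantities then equal $\tau_p$. For the general case, define
\[ X^-_{p,\theta}=X_\theta(Z\cap P_p,Z\setminus P_p),\qquad X^+_{p,\theta}=X_\theta(Z\cap Q_p,Z\setminus Q_p). \]
By Lemma~\ref{lem:uncross}, both $X_\theta(Y_p,N_p)$ and $X_\theta(Y_p+x,N_p+y)$ contain $X^-_{p,\theta}$ and are contained in $X^+_{p,\theta}$. Subtract the two corresponding instances of~\eqref{eq:lin}. By~\eqref{eq:mass} and~\eqref{eq:tau}, the error is at most
\[ \omega_p=\int_0^1m\big(X^+_{p,\theta}\setminus X^-_{p,\theta}\big)\,d\theta. \]
For each $\theta$, the sets $X^+_{p,\theta}\setminus X^-_{p,\theta}$ are pairwise disjoint. Indeed, apply the second part of Lemma~\ref{lem:uncross} in the first case of (S2), and the first part in the other two cases. Hence $\sum_p\omega_p\le2b\alpha$. Declare $p$ exceptional if $\omega_p>\alpha$.
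\end{proof}

\paragraph{Misplaced Vertices.}
It remains to control cuts that put an endpoint on the wrong side of a segment. Call $X$ \emph{$(p,i)$-admissible} if $Y_p^i\subseteq X\subseteq V\setminus N_p^i$. Say that $X$ \emph{misplaces} $u$, relative to $p$, if $u\in X\setminus Q_p$ or $u\in P_p\setminus X$.

\begin{definition}[Repairable Pair]
Pair $i$ is repairable if the following holds for every $p$, every $(p,i)$-admissible $X$, and every endpoint $u$ of pair $i$ that $X$ misplaces. Let $D\in\{X,V\setminus X\}$ be the side containing $u$. Then there is a $(p,i)$-admissible $X'$ that misplaces neither $u$ nor any vertex not misplaced by $X$, and satisfies
\begin{equation}\label{eq:repair}
f(X')\le f(X)-\kappa_g(u,V\setminus D)+\tau_p+\alpha.
\end{equation}
\end{definition}

Informally, misplacing $u$ costs as much as a cut around $u$, less a discount of $\tau_p+\alpha$. The next lemma shows that each larger discount is paid for by the boundary of a region containing $u$. It is proved in Appendix~\ref{app:many}.

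\begin{lemma}\label{lem:many}
Let $C\subseteq R\subseteq V$ and $\gamma>0$. Let $D_1,\dots,D_t\subseteq V$ be such that the sets $D_j\cap C$ are pairwise disjoint, and let $u_j\in D_j\cap C$. Suppose that, for every $j$ and every $R'$ with $C\subseteq R'\subseteq R$,
\[ f(D_j\setminus R')\ge f(D_j)-\kappa_g(u_j,V\setminus D_j)+\gamma. \]
Then $t\gamma\le2f(R)+m(R)$.
\end{lemma}

\begin{claim}\label{cl:repair}
For every outcome of the sample, at most $32|A|+48b$ of the $K$ pairs are not repairable.
\end{claim}
\begin{proof}
For each such index $i$, fix a witness $(p_i,X_i,u_i,D_i)$. Note that $u_i\notin I_{p_i}$. For a set $\mathcal S$ of segments, \emph{keep} $i$ if $p_i\in\mathcal S$ and $u_i$ belongs to
\[ Z_*=Z\setminus\bigcup_{p\in\mathcal S}I_p. \]
Since $u_i$ lies in at most one interior, a uniformly random $\mathcal S$ keeps $i$ with probability at least $1/4$. Fix an $\mathcal S$ that keeps at least a quarter of the indices.

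For $j\ge0$, put $\gamma=2^j\alpha$. Let class $j$ consist of the segments with $\gamma\le\tau_p+\alpha<2\gamma$, and let $k_j$ be their number. Deleting their edges $e_p$ divides $\T$ into regions. Suppose a region $R$ is incident to $d_R$ deleted edges. Every edge of $g$ leaving $R$ crosses one of the corresponding $d_R$ cuts, so
\begin{equation}\label{eq:region}
f(R)\le g(R)+m(R)\le2\gamma d_R+m(R).
\end{equation}

Consider the kept indices $i$ for which $p_i$ is in class $j$ and $u_i\in R$. We check the hypotheses of Lemma~\ref{lem:many} for their sets $D_i$, with $C=Z_*\cap R$. Clearly $u_i\in D_i\cap C$. Write $p=p_i$. The region $R$ lies entirely on one side of $S_p$, and $C$ avoids $I_p$. There are two cases.
\begin{itemize}
\item If $u_i\in X_i\setminus Q_p$, then $D_i=X_i$, $R\cap S_p=\emptyset$ and $C\cap Q_p=\emptyset$. For $C\subseteq R'\subseteq R$, put $X'=X_i\setminus R'$.
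\item If $u_i\in P_p\setminus X_i$, then $D_i=V\setminus X_i$, $R\subseteq S_p$ and $C\subseteq P_p$. For $C\subseteq R'\subseteq R$, put $X'=X_i\cup R'$.
\end{itemize}
In both cases, admissibility of $X_i$ gives $D_i\cap C\subseteq Z\setminus Z^i$. The sets $Z\setminus Z^i$ are pairwise disjoint. In both cases, $X'$ is admissible, does not misplace $u_i$, and misplaces no new vertex. So $X'$ violates~\eqref{eq:repair}. Since $f(X')=f(D_i\setminus R')$, $f(X_i)=f(D_i)$ and $\tau_p+\alpha\ge\gamma$, this gives the remaining hypothesis.

By Lemma~\ref{lem:many} and~\eqref{eq:region}, there are at most $4d_R+3m(R)/\gamma$ such indices. Now $\sum_Rd_R=2k_j$ and $\sum_Rm(R)\le2b\alpha$. Class $j$ therefore accounts for at most $8k_j+6b\,2^{-j}$ kept indices. Summing over $j$ gives at most $8|A|+12b$, and multiplying by four proves the claim.
\end{proof}

Call $i$ \emph{good} if pair $i$ is repairable, has no endpoint in the interior of an exceptional segment, and has the property in Claim~\ref{cl:iso}.

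\begin{claim}\label{cl:good}
If $i$ is good, then $\lambda-\alpha\le h^{Z^i}\le\lambda+3\alpha$ on pair $i$, where $\lambda$ is the value of $\lambda_g$ on that pair.
\end{claim}
\begin{proof}
If an ordering $(x,y)$ of the pair is aligned with $p$, then $Y_p^i+x=Y_p+x$ and $N_p^i+y=N_p+y$. Hence
\begin{equation}\label{eq:delta}
\ell_p^{Z^i}(x,y)=\ell_p^Z(x,y)+\Delta_p,\qquad\text{where }\ \Delta_p=\kappa_f(Y_p,N_p)-\kappa_f(Y_p^i,N_p^i)\ge0.
\end{equation}

\noindent\textbf{Lower bound.}
By~\eqref{eq:iso}, each finite term $\kappa_f(x,Z_0+y)$ is at least $\lambda-\alpha$. By~\eqref{eq:delta} and Claim~\ref{cl:aligned}, so is each aligned term $\ell_p^{Z^i}(x,y)$.

Suppose $(x,y)$ is not aligned with $p$ and its term is finite. Let $X$ attain $\kappa_f(Y_p^i+x,N_p^i+y)$. Then $X$ is $(p,i)$-admissible and misplaces some $u\in\{x,y\}$. The side $D$ containing $u$ excludes the other endpoint, so $\kappa_g(u,V\setminus D)\ge\lambda$. By~\eqref{eq:repair},
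\[ \kappa_f(Y_p^i,N_p^i)\le f(X)-\lambda+\tau_p+\alpha. \]
This is the inequality $\ell_p^{Z^i}(x,y)\ge\lambda-\alpha$.

\smallskip\noindent\textbf{Upper bound.}
Let $e$ be an edge of least value on the tree path joining the pair, and let $S$ be the set of vertices below $e$. Then $g(S)=\lambda$. Order the pair so that $x\in S$ and $y\notin S$. If $S$ contains no anchor, then $x\notin Z_0$ and $\kappa_g(x,Z_0+y)\le\lambda$. Equation~\eqref{eq:iso} finishes this case.

Otherwise, $e$ lies on a segment $p$, by (S3). Then $P_p\subseteq S\subseteq Q_p$ and $\tau_p\le\lambda$. The ordering is aligned with $p$, and $S$ is feasible for $\kappa_g(Y_p+x,N_p+y)$. Claim~\ref{cl:aligned} gives $\ell_p^Z(x,y)\le\lambda+\alpha$. By~\eqref{eq:delta}, it remains to prove $\Delta_p\le2\alpha$.

Start with a set $X$ attaining $\kappa_f(Y_p^i,N_p^i)$, and repair its misplaced endpoints one at a time. If $y$ is misplaced, then $y\in X\setminus Q_p$. The tree path from $x$ to $y$ passes through $\bar p$, and $\bar p\notin X$ by admissibility. Therefore
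\[ \kappa_g(y,V\setminus X)\ge\lambda_g(y,\bar p)\ge\lambda\ge\tau_p. \]
If $x$ is misplaced, then $x\in P_p\setminus X$. The path passes through $p\in X$, so likewise $\kappa_g(x,X)\ge\lambda_g(x,p)\ge\tau_p$. By~\eqref{eq:repair}, each repair increases the value under $f$ by at most $\alpha$. After at most two repairs, the set is feasible for $\kappa_f(Y_p,N_p)$. Thus $\Delta_p\le2\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
Let $c_p$ count the sampled pairs with an endpoint in $I_p$. By (S1) and (S2),
\[ \E\sum_pc_p^2\le\sum_p\big(K\nu(I_p)+K^2\nu(I_p)^2\big)\le2K+2K^2/k. \]
By Cauchy--Schwarz, the exceptional segments contribute at most $(2b\sum_pc_p^2)^{1/2}$ indices that are not good. Together with Claims~\ref{cl:iso} and~\ref{cl:repair}, the expected fraction of indices that are not good is at most
\[ \frac{2b}k+\frac{288k+48b}K+\sqrt{2b\Big(\frac2K+\frac2k\Big)}\le0.002+0.073+0.064<\frac14. \]
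The pairs are exchangeable, and pair $i$ is independent of $Z^i$. By Claim~\ref{cl:good}, some set $Z'\supseteq A$ with $|Z'|\le|A|+2K$ therefore makes $h^{Z'}$ accurate to within $3\alpha$ on at least $3/4$ of the mass of $\mu$. Replace each $\tau_p$ by the nearest number of the form $\lambda_f(p,\bar p)+j\alpha$ with $j$ an integer and $|j|\le b$. Since $|\tau_p-\lambda_f(p,\bar p)|\le b\alpha$, the error increases by at most $\alpha$.

Given $f$ and $\alpha$, the resulting function is determined by the following data:
\begin{itemize}
\item the sets $Z_0\subseteq A\subseteq Z'$, and the map $p\mapsto\bar p$;
\item for each $u\in Z'$, the nearest anchor at or above $u$, and the segment (if any) whose interior contains $u$;
\item the rounding integer $j$ for each segment.
\end{itemize}
Indeed, the first two items determine every $Z'\cap P_p$ and $Z'\cap Q_p$. They have $n^{O(b)}$ possible values. The third has at most $(2b+1)^{\min\{n,9k\}}=n^{O(b)}$ possible values. Let $\mathcal F$ consist of all functions that arise in this way as $g$ and $\mu$ vary.
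\end{proof}

This completes the proofs of Theorems~\ref{thm:cover} and~\ref{thm:main}.

\section{Releasing Minimum Cut Values of Directed Graphs}\label{sec:dir}
For directed graphs, the weights are indexed by ordered pairs, and $\lambda(x,y)$ is the maximum flow value from $x$ to $y$. Optimal cuts may now cross. As a result, the linearized release can be a Kronecker product. The following attack combines Hadamard decoding, due to Dwork and Yekhanin~\cite{DY}, with the alternating sums of~\cite{KRS}. Similar product queries were used for triangle counting by Eden \emph{et al.}~\cite{ELRS}.

\begin{theorem}\label{thm:dir}
Every $(1,0.1)$-private mechanism that releases all directed minimum cut values with failure probability $0.1$ has error $\Omega(n)$.
\end{theorem}

Gaussian noise on the $n(n-1)$ values gives error $O(n\sqrt{\log n})$, so the bound is tight up to a logarithmic factor.

\begin{proof}
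Let $d$ be the largest power of two with $6d\le n$. Let $H$ be a $d\times d$ Hadamard matrix, and let the secret $S\in\{0,1\}^{d\times d}$ be uniformly random. Use $d$ left vertices and $d$ right vertices, with an arc of weight $S_{ab}$ from left vertex $a$ to right vertex $b$. For each $i\le d$ and $s\in\{-1,1\}$, add a source $x_{i,s}$ and a sink $y_{i,s}$. The source has arcs of weight $d$ to the left vertices $a$ with $H_{ia}=s$. The sink has arcs of weight $d$ from the right vertices $b$ with $H_{ib}=s$. Leave any remaining vertices isolated. Then
\[ \lambda(x_{i,s},y_{j,t})=\sum_{a:H_{ia}=s}\ \sum_{b:H_{jb}=t}S_{ab},\qquad\text{so}\qquad \sum_{s,t\in\{-1,1\}}st\,\lambda(x_{i,s},y_{j,t})=(HSH^\top)_{ij}. \]
A release with error $\alpha$ gives each entry of $HSH^\top$ to within $4\alpha$. Since $H/\sqrt d$ is orthogonal, inversion recovers $S$ with Frobenius error at most $4\alpha$. After rounding, at most $64\alpha^2$ bits are wrong.

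On the other hand, $(\eps,\delta)$-privacy forces any guess of a given bit to be wrong with probability at least $(1-\delta)/(1+e^\eps)$, which here exceeds $0.24$. Thus $0.24\le0.1+64\alpha^2/d^2$, and $\alpha\ge d/22=\Omega(n)$.
\end{proof}

\appendix
\section{Preliminaries about Minimum Cuts}\label{app:uncross}
\begin{proof}[Proof of Lemma~\ref{lem:uncross}]
By the first inequality in~\eqref{eq:sub}, the intersection of two optimal sets for $(Y,N)$ is optimal. So there is a unique minimal one. Write $X=X_w(Y,N)$ and $X'=X_w(Y',N')$.

In the first case, $X\cap X'$ is feasible for $(Y,N)$ and $X\cup X'$ is feasible for $(Y',N')$. The first inequality in~\eqref{eq:sub} makes both optimal. Minimality gives $X\cap X'=X$.

In the second case, $X\setminus X'$ is feasible for $(Y,N)$ and $X'\setminus X$ is feasible for $(Y',N')$. The second inequality in~\eqref{eq:sub} makes both optimal. Minimality gives $X\setminus X'=X$.
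\end{proof}

\section{An Uncrossing Inequality for Many Sets}\label{app:many}
\begin{proof}[Proof of Lemma~\ref{lem:many}]
Let $R_*$ minimize $f$ among the sets $R'$ with $C\subseteq R'\subseteq R$. Put $U_j=R_*\setminus D_j$ and $\rho_j=\kappa_g(u_j,V\setminus D_j)$. By~\eqref{eq:sub} and the hypothesis,
\begin{equation}\label{eq:U}
f(U_j)\le f(R_*)+f(D_j)-f(D_j\setminus R_*)\le f(R_*)+\rho_j-\gamma.
\end{equation}
If $t=1$, let $W=R_*\cap D_1$. Then $\rho_1-m(R)\le f(W)\le f(R_*)+f(U_1)$, and~\eqref{eq:U} gives the result.

Suppose $t\ge2$. For $v\in V$, let $\Gamma(v)=\{j:v\notin U_j\}$. Define
\[ W_j=\{v:\Gamma(v)=\{j\}\}\quad(1\le j\le t),\qquad E_h=\{v:|\Gamma(v)|<h\}\quad(3\le h\le t). \]
We claim that
\begin{equation}\label{eq:many}
\sum_{j=1}^tf(W_j)+\sum_{h=3}^tf(E_h)\le\sum_{j=1}^tf(U_j).
\end{equation}
It suffices to count how often a single edge $vv'$ contributes to each side. Its count on the right is $|\Gamma(v)\triangle\Gamma(v')|$. If $\Gamma(v)=\Gamma(v')$, both counts vanish. Otherwise, write $c=|\Gamma(v)|\ge c'=|\Gamma(v')|$.
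\begin{itemize}
\item If $c\le2$, the edge crosses no $E_h$. Its count on the left is the number of singletons among $\Gamma(v),\Gamma(v')$. This equals $2$ only if the count on the right also equals $2$, and the count on the right is always at least $1$.
\item If $c\ge3$, its count on the left is $c-\max\{c',2\}+\mathbf 1[c'=1]$. This is at most $c-c'\le|\Gamma(v)\triangle\Gamma(v')|$.
\end{itemize}
This proves~\eqref{eq:many}.

Vertices outside $R_*$ have $|\Gamma(v)|=t$. Vertices of $C$ have $|\Gamma(v)|\le1$, because the sets $D_j\cap C$ are disjoint. Hence $C\subseteq E_h\subseteq R_*$, and so $f(E_h)\ge f(R_*)$. Also, the sets $W_j$ are disjoint and satisfy $u_j\in W_j\subseteq D_j\cap R_*$. Therefore $g(W_j)\ge\rho_j$, and~\eqref{eq:mass} gives $\sum_jf(W_j)\ge\sum_j\rho_j-m(R)$. Substituting these bounds and~\eqref{eq:U} into~\eqref{eq:many} yields
\[ \sum_j\rho_j-m(R)+(t-2)f(R_*)\le tf(R_*)+\sum_j\rho_j-t\gamma. \]
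Thus $t\gamma\le2f(R_*)+m(R)\le2f(R)+m(R)$.
\end{proof}
\end{document}
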